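\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\opt}{\mbox{\normalfont\textsc{opt}}}
\newcommand{\lp}{\mbox{\normalfont\textsc{lp}}}
\newcommand{\qs}{\mbox{\normalfont\textsc{qs}}}
\newcommand{\vbp}{\mbox{\normalfont 2VBP}}

\begin{document}

\title{Two-dimensional vector bin packing with asymptotic ratio $7/6+\eps$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Continuing the work of Bansal et al.\ and of Kulik et al., we study
{\sc two-dimensional vector bin packing} (\vbp). In this problem,
vectors in $[0,1]^2$ are to be partitioned into as few sets as
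possible, such that every set sums to at most $1$ in both coordinates.
For every fixed $\eps>0$ we give a deterministic polynomial time
algorithm with an asymptotic approximation ratio of at most
$\frac76+\eps$. The best previous ratio was $\frac43+\eps$, obtained by
a randomized algorithm. We adapt the linear program with windows that
Epstein and Levin used for bin packing with general cost structures,
and precede it by a step that packs some bins without any rounding. For
this step we develop a local search algorithm for set packing with
quotas, which handles sets of different cardinalities simultaneously.
\end{abstract}

\section{Introduction}
\label{sec:intro}
Vector bin packing \cite{GGJY,CKPT} is the extension of bin packing to
items that consume several resources. With one resource the problem has
an asymptotic approximation scheme \cite{FL}. With two resources it has
none, unless P${}={}$NP \cite{Woe,Ray}, and the best achievable ratio
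is unknown.

A typical application is the placement of services on identical
servers. Every service needs a share of the processor and a share of
the memory, and neither resource of a server may be overloaded. The
operator wishes to run all the services on a small number of servers.

Formally, an input of {\sc two-dimensional vector bin packing} (\vbp)
is a set of items $I=\{1,\ldots,n\}$, where item $i$ has a rational size
$s_i=(s_i^1,s_i^2)\in[0,1]^2$. For $B\subseteq I$ we write
$s(B)=\sum_{i\in B}s_i$. Vectors are compared coordinatewise, and $B$
is {\it feasible} if $s(B)\leq(1,1)$. A solution is a partition of $I$
into feasible sets, called bins, and \opt\ denotes the smallest number
of bins in a solution.

An algorithm has an {\it asymptotic approximation ratio} of at most
$\rho$ if it always uses at most $\rho\cdot\opt+c$ bins, where $c$ does
not depend on the input. If $c=0$, the ratio is called {\it absolute}.
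We write $O_\eps(1)$ for a quantity bounded by a function of $\eps$
alone.

Garey, Graham, Johnson and Yao \cite{GGJY} obtained an asymptotic ratio
of $2.7$ for \vbp, and Fernandez de la Vega and Lueker \cite{FL}
obtained $2+\eps$. Kellerer and Kotov \cite{KK} gave an absolute ratio
of $2$. Bansal, Caprara and Sviridenko \cite{BCS} used randomized
rounding to reach an asymptotic ratio of $1+\ln2+\eps\approx1.693$.
Bansal, Eli\'a\v{s} and Khan \cite{BEK} obtained $\frac32+\eps$, even
as an absolute ratio. They also stated an asymptotic ratio of about
$1.406$, but a flaw in that analysis is reported in \cite{KMS}. The best
bound to date (see also the recent account in \cite{KKRSV}) is the
randomized asymptotic $(\frac43+\eps)$-approximation of Kulik, Mnich
and Shachnai \cite{KMS}. On the negative side, Ray \cite{Ray}, who
repaired an argument of Woeginger \cite{Woe}, showed that an asymptotic
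ratio below $\frac{600}{599}$ is NP-hard to achieve, and pointed to the
gap between this bound and $\frac43$. It has been open whether any
ratio below $\frac43$ is possible.

We answer this question affirmatively. For every fixed $\eps>0$ we give
a deterministic polynomial time algorithm that uses at most
\[
\left(\tfrac76+\eps\right)\opt+O_\eps(1)
\]
bins. This halves the excess over \opt\ in the best known guarantee. We
do not close the remaining gap to the lower bound, and the degree of
the polynomial in the running time depends on $\eps$.

Our treatment of small items follows the work of Epstein and Levin \cite{EL12} on bin
packing with general cost structures, where the cost of a bin is a
concave function of the number of its items. There too, two quantities
must be controlled in every bin, namely size and cardinality, so small
items cannot simply be added at the end. Their scheme, which builds on
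\cite{EL10}, gives every configuration of large items a two-dimensional
{\it window}. A linear program assigns the small items to windows, and
the few small items that cause an overflow are moved to new bins. The
same paper presents the algorithm {\sc MatchHalf}, which packs a
deliberately limited number of pairs using a matching, and leaves the
other items to a second method. Our algorithm has a similar two-step form. First we pack a
limited number of bins that have at most six items each, and then we
pack all other items using a linear program with windows.

We also rely on ideas from earlier work on \vbp. Bansal et al.\
\cite{BEK} showed that if a bin has some free space in one dimension,
then its items can be rounded to a constant number of sizes. They
treated bins that are filled by two items separately, by guessing how
many items of each kind these bins hold and applying the
multi-objective matching algorithm of \cite{CVZ}. Kulik et al.\
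\cite{KMS} classified the bins that are full in both dimensions by the
number $k$ of their large items, and exploited the fact that removing
any one large item creates free space. Their iterative rounding pays
$\frac{k+1}{k}$ for such a bin. They handle $k=2$ by a matching, and
the case $k=3$ gives the ratio $\frac43$.

Our linear program pays $\frac{k}{k-1}$ for such a bin, which is at
most $\frac76$ if $k\geq7$. Its value depends only on the number of
remaining large items of each kind. Therefore, in the first step we do
not have to find the bins of an optimal solution. It is enough to find
disjoint feasible sets of the same {\it types}, provided that we do not
take more sets of any type than the optimal solution has. Every missing
set of $k$ items costs an additional $\frac1{k-1}$. This is a set
packing problem with quotas.

The main new ingredient is an algorithm for this problem. Hurkens and
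Schrijver \cite{HS} proved that, without quotas, exchanges of bounded
size find almost a $\frac2k$ fraction of the maximum number of disjoint
$k$-sets. This suggests a loss of $(1-\frac2k)/(k-1)\leq\frac16$ per
bin. However, sets of different cardinalities compete for the same
items, and the quotas forbid some of the exchanges. Both effects turn
the problem into a weighted one, and for general weights such a local
search guarantees only about a $\frac1{k-1}$ fraction \cite{AH}. We show
that the loss of $\frac16$ can nevertheless be attained. As in
non-oblivious local search \cite{KMSV,Ber}, our search is guided by an
auxiliary objective. In our case this objective is a concave function
of the numbers of chosen sets of the different types.

Section \ref{sec:prelim} contains two examples and the definition of the
set packing problem. The local search algorithm is presented and
analyzed in Section \ref{sec:search}. The algorithm for \vbp, which is
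the main result, is given in Section \ref{sec:main}.

\section{Preliminaries}
\label{sec:prelim}
We begin with two examples that explain the form of the algorithm, and
then state the definitions and the one known fact that the analysis
needs.

First, suppose that every item has a size of the form
$(\frac13+x,\frac13-x)$ with $|x|\leq\frac16$. Any two items fit into a
bin, and no four do. Three items fit if and only if their values of $x$
sum to zero. If an optimal solution consists of triples, then rounding
up the sizes, however slightly, destroys all its bins, and packing the
items in pairs loses a factor of $\frac32$. Thus some bins have to be
found using the exact sizes.

Second, consider $N$ items of size $(0.6,0.6)$ and $2N$ items of size
$(0.2,0.2)$. An optimal solution consists of $N$ triples. Pairing the
smaller items also gives $N$ disjoint feasible sets, but then $N$
further bins are needed. Thus it does not suffice to find many feasible
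sets. The kinds of items that they use must be controlled as well.

An instance of {\sc set packing with quotas} consists of a ground set
$U$ and a family $\F$ of subsets of $U$, which is partitioned into
{\it types}. The set of types is denoted by $\T$. All sets of type
$\tau$ have the same cardinality $k_\tau\in\{2,\ldots,6\}$, and type
$\tau$ has an integer {\it quota} $q_\tau\geq0$. A {\it selection} is a
subfamily $\A\subseteq\F$ of pairwise disjoint sets, and $z_\tau(\A)$
is the number of its sets of type $\tau$. It {\it respects the quotas}
if $z_\tau(\A)\leq q_\tau$ for all $\tau$. In this case its
{\it deficit} is
\[
D(\A)=\sum_{\tau\in\T}\frac{q_\tau-z_\tau(\A)}{k_\tau-1}.
\]
The quotas are {\it attainable} if some selection has exactly $q_\tau$
sets of type $\tau$ for every $\tau$.

We use the following standard property of linear programs.

\begin{lemma}[see \cite{Sch}]
\label{lem:vertex}
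Consider a feasible and bounded linear program in non-negative
variables, which has $r$ constraints apart from bounds on single
variables. An optimal vertex can be computed in polynomial time. In
every vertex, all but at most $r$ of the variables are equal to one of
their bounds.
\end{lemma}

In the rest of the paper, $0<\eps\leq\frac1{10}$ is fixed and
$\frac1\eps$ is an integer.

\section{A local search algorithm \qs}
\label{sec:search}
In this section we show that if the quotas are attainable, then a
selection with a deficit of roughly $\frac16\sum_\tau q_\tau$ can be
found in polynomial time. Let
\[
T=\frac{21}{\eps},\qquad p=25^T,\qquad \Lambda=7pT.
\]
The algorithm uses the constants $M_k$ below, and the analysis also
uses the constants $\lambda_k$.
\[
\begin{array}{c|ccccc}
k&2&3&4&5&6\\ \hline
M_k&10&3&1&1/4&1/10\\
\lambda_k&18&24&36&72&72
\end{array}
\]
They satisfy
\begin{equation}
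\label{eq:constants}
36+\lambda_kM_k=\frac{216}{k-1}\qquad(2\leq k\leq6).
\end{equation}
For a type $\tau$ and any integer $j$, let
\[
g_\tau(j)=\min\left\{M_{k_\tau},\ \frac{\max\{0,q_\tau-j\}}{\Lambda}\right\}.
\]
This is the profit of the $j$-th set of type $\tau$. It equals
$M_{k_\tau}$ as long as the quota is far away, and it decreases slowly
to zero as the quota is approached. The {\it potential} of a selection
is
\[
\Phi(\A)=\sum_{\tau\in\T}\ \sum_{j=1}^{z_\tau(\A)}g_\tau(j).
\]
Given the current selection $\A$ and another selection $\X$, let $N(\X)$
be the family of sets of $\A$ that intersect some set of $\X$.

\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
{\bf Algorithm} {\sc QuotaSearch} (\qs)
\begin{enumerate}
\item Start with $\A=\emptyset$.
\item \label{step:search} Search exhaustively for a selection $\X$ with
$|\X|\leq p$ such that $\A'=(\A\setminus N(\X))\cup\X$ satisfies
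$\Phi(\A')>\Phi(\A)$. If there is none, output $\A$ and stop.
\item For every type $\tau$ with $z_\tau(\A')>q_\tau$, delete
$z_\tau(\A')-q_\tau$ sets of this type from $\A'$. Replace $\A$ by
$\A'$ and return to Step \ref{step:search}.
\end{enumerate}
\end{minipage}}
\end{center}

The deletions do not change the potential, since $g_\tau(j)=0$ for
$j\geq q_\tau$. The potential is an integer multiple of
$\frac1{20\Lambda}$ and is at most $10|U|$, so there are at most
$200\Lambda|U|$ improvements. Each search tests at most $(|\F|+1)^p$
selections. Hence \qs\ runs in polynomial time and returns a selection
that respects the quotas, whether or not they are attainable.

For the analysis, let $\A$ be the output, let $z_\tau=z_\tau(\A)$, and
let $\OO$ be a selection that attains the quotas. We regard $\OO$ and
$\A$ as disjoint families, so a set that belongs to both has two
copies. Define the weights
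\[
w^-_\tau=g_\tau(z_\tau+p),\qquad w^+_\tau=g_\tau(z_\tau-6p).
\]
The function $g_\tau$ is non-increasing and changes by at most
$\frac1\Lambda$ in each step. Therefore
\begin{equation}
\label{eq:close}
0\leq w^-_\tau\leq w^+_\tau\leq M_{k_\tau}
\qquad\mbox{and}\qquad w^+_\tau-w^-_\tau\leq\frac1T.
\end{equation}
A set $O\in\OO$ of type $\tau$ gets the weight $w(O)=w^-_\tau$, and a
set $A\in\A$ of type $\tau$ gets the weight $w(A)=w^+_\tau$.

\begin{lemma}
\label{lem:exchange}
If $\X\subseteq\OO$ and $|\X|\leq p$, then
$\sum_{O\in\X}w(O)\leq\sum_{A\in N(\X)}w(A)$.
\end{lemma}
\begin{proof}
Remove the sets of $N(\X)$ from $\A$ one at a time, and then insert the
sets of $\X$ one at a time. As $|N(\X)|\leq6p$, the number of sets of
type $\tau$ stays between $z_\tau-6p$ and $z_\tau+p$. So removing $A$
decreases the potential by at most $w(A)$, and inserting $O$ increases
it by at least $w(O)$. Since \qs\ stopped, the total change is not
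positive.
\end{proof}

We next turn this property into two numbers for each element, which
satisfy a separate condition for each set. The numbers come from a
recursion of the kind used in max-product message passing (see, e.g.,
\cite{BSS}).

\begin{lemma}
\label{lem:prices}
There are numbers $a_e,d_e\geq0$ for $e\in U$, and $\eta_O\geq0$ for
$O\in\OO$, such that $\sum_{O\in\OO}\eta_O\leq60|\OO|/T$ and the
following hold.
\begin{enumerate}
\item[(i)] If $e$ belongs to no set of $\A$, then $a_e=d_e=0$.
\item[(ii)] If $e\in A\in\A$, then $d_e+\sum_{f\in A}a_f=w(A)$.
\item[(iii)] If $O\in\OO$, then
$\sum_{e\in O}(a_e+d_e)-\max_{e\in O}d_e\geq w(O)-\eta_O$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A(e)\in\A$ and $O(e)\in\OO$ be the sets containing $e$, if they
exist. Put $a^0_e=0$, and for $t\geq0$ define
\[
b^t_e=w(A(e))-\sum_{f\in A(e)\setminus\{e\}}a^t_f,\qquad
a^{t+1}_e=\max\Big\{0,\ w(O(e))-\sum_{f\in O(e)\setminus\{e\}}b^t_f\Big\}.
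\]
Here $b^t_e=0$ if $A(e)$ does not exist, and $a^{t+1}_e=0$ if $O(e)$
does not exist. We claim that
\begin{equation}
\label{eq:ab}
a^t_e\leq b^t_e\qquad\mbox{for all $e\in U$ and $0\leq t\leq T$.}
\end{equation}

The recursion may visit a set several times, so we first extend Lemma
\ref{lem:exchange} to multisets. Let $\mu$ assign a non-negative
integer to every set of $\OO$ and of $\A$. The {\it length} of $\mu$ is
$\sum_{O\in\OO}\mu(O)$, and its {\it gain} is
$\sum_{O\in\OO}\mu(O)w(O)-\sum_{A\in\A}\mu(A)w(A)$. Let $Z$ be the set
of elements $e$ for which both $O(e)$ and $A(e)$ exist. The
{\it excess} of $\mu$ is the vector $(\mu(O(e))-\mu(A(e)))_{e\in Z}$.
All three quantities are linear in $\mu$.

If $\mu$ has length at most $p$ and excess at most the zero vector,
then its gain is at most $0$. Indeed, for $j\geq1$ let
$\X_j=\{O\in\OO:\mu(O)\geq j\}$. Then $|\X_j|\leq p$, and every
$A\in N(\X_j)$ has $\mu(A)\geq j$. By Lemma \ref{lem:exchange},
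\[
\sum_{O\in\OO}\mu(O)w(O)=\sum_{j\geq1}\sum_{O\in\X_j}w(O)
\leq\sum_{j\geq1}\sum_{A\in N(\X_j)}w(A)\leq\sum_{A\in\A}\mu(A)w(A).
\]

Let $\chi_e\in\mathbb{R}^Z$ be the unit vector of $e$ if $e\in Z$, and
the zero vector otherwise. A single copy of $O\in\OO$ has excess
$\sum_{f\in O}\chi_f$, and a single copy of $A\in\A$ has excess
$-\sum_{f\in A}\chi_f$. Let $\sigma_t=(25^t-1)/24$. We construct
multisets $\mu^t_e$ and $\nu^t_e$ with the following properties:
\[
\begin{array}{c|ccc}
&\mbox{gain}&\mbox{excess}&\mbox{length}\\ \hline
\mu^t_e&a^t_e&\leq\chi_e&\leq\sigma_t\\
\nu^t_e&-b^t_e&\leq-\chi_e&\leq5\sigma_t
\end{array}
\]
Let $\mu^0_e=0$. If $A(e)$ does not exist, let $\nu^t_e=0$, and note
that $\chi_e=0$ in this case. Otherwise, let $\nu^t_e$ be one copy of
$A(e)$ plus $\sum_{f\in A(e)\setminus\{e\}}\mu^t_f$. If $a^{t+1}_e=0$,
let $\mu^{t+1}_e=0$. Otherwise, let $\mu^{t+1}_e$ be one copy of $O(e)$
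plus $\sum_{f\in O(e)\setminus\{e\}}\nu^t_f$. The properties follow by
induction, using linearity and $\sigma_{t+1}=1+25\sigma_t$. For
$t\leq T$, the multiset $\mu^t_e+\nu^t_e$ has excess at most zero and
length at most $6\sigma_t\leq p$. Its gain is $a^t_e-b^t_e$, which
proves (\ref{eq:ab}).

The map from $a^t$ to $a^{t+1}$ is monotone, being a composition of two
order-reversing maps. Since $a^1\geq0=a^0$, every $a^t_e$ is
non-decreasing in $t$. By (\ref{eq:ab}) we have
$a^T_e\leq b^T_e\leq10$, and $a^T_e=0$ outside the at most $6|\OO|$
elements covered by $\OO$. Hence some $t<T$ satisfies
$\sum_{e\in U}(a^{t+1}_e-a^t_e)\leq60|\OO|/T$. For this $t$, let
\[
a_e=a^t_e,\qquad d_e=b^t_e-a^t_e,\qquad
\eta_O=\sum_{e\in O}(a^{t+1}_e-a^t_e).
\]
The sets of $\OO$ are disjoint, so the bound on $\sum\eta_O$ holds.
Inequality (\ref{eq:ab}) gives $d_e\geq0$ and (i). Property (ii) is the
definition of $b^t_e$. Finally, for every $e\in O\in\OO$,
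\[
w(O)\leq a^{t+1}_e+\sum_{f\in O\setminus\{e\}}b^t_f
\leq\eta_O+\sum_{f\in O}(a_f+d_f)-d_e,
\]
which gives (iii).
\end{proof}

We compare $\A$ and $\OO$ using a weighting function of these two
numbers. Let $\psi(0,0)=0$, and for every other pair $a,d\geq0$ let
\[
\psi(a,d)=\min\{18+18a+9d,\ \ 12+24a+8d,\ \ 6+48a+12d\}.
\]
This function is non-negative, and it is non-decreasing in each
argument. It is also concave on the non-negative quadrant: a minimum of
affine functions is concave, and lowering its value at the origin,
which is an extreme point of the quadrant, preserves concavity. The
next lemma will be applied to the sets of $\A$, and the one after it to
the sets of $\OO$.

\begin{lemma}
\label{lem:upper}
Let $2\leq k\leq6$ and $a_1,\ldots,a_k,d\geq0$, and suppose that
$w=d+\sum_ia_i\leq M_k$. Then
$\sum_{i=1}^k\psi(a_i,d)\leq36+\lambda_kw$.
\end{lemma}
\begin{proof}
For $k=2$, the first expression in the definition of $\psi$ bounds the
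sum by $36+18w$. For $k=3$, the second one bounds it by $36+24w$. For
$k\geq4$, the third one bounds it by
$6k+48\sum_ia_i+12kd\leq6k+12kw$. If $k$ is $5$ or $6$, this is at most
$36+72w$. If $k=4$, then $w\leq1$, and so $24+48w\leq36+36w$.
\end{proof}

\begin{lemma}
\label{lem:lower}
Let $2\leq k\leq6$, let $a_i,d_i\geq0$ for $1\leq i\leq k$, and let
$v=\sum_i(a_i+d_i)-\max_id_i$. Then
$\sum_{i=1}^k\psi(a_i,d_i)\geq\lambda_k\min\{v,M_k\}$.
\end{lemma}
\begin{proof}
Assume that $d_1\geq\cdots\geq d_k$, and put $d_{k+1}=0$. Decrease $d_1$
to $d_2$, which does not change $v$. If $v>M_k$, multiply all the
numbers by $M_k/v$. These steps do not increase the left hand side and
do not change the right hand side. We may thus assume that $d_1=d_2$
and $v\leq M_k$.

Consider the following points in the space of the $2k$ variables. For
$1\leq i\leq k$, the point $P_i$ has $a_i=M_k$. For $2\leq j\leq k$,
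the point $Q_j$ has $d_1=\cdots=d_j=\frac{M_k}{j-1}$. All other
coordinates of these points are zero. The given point equals
\[
\sum_{i=1}^k\frac{a_i}{M_k}\,P_i+
\sum_{j=2}^k\frac{(j-1)(d_j-d_{j+1})}{M_k}\,Q_j .
\]
The coefficients are non-negative, and their sum is
$(\sum_ia_i+\sum_{j\geq2}d_j)/M_k=v/M_k\leq1$. We give the remaining
coefficient to the origin. By concavity, it suffices to show that the
left hand side of the lemma is at least $\lambda_kM_k$ at every $P_i$
and every $Q_j$. Its values at these points are $\psi(M_k,0)$ and
$j\cdot\psi(0,\frac{M_k}{j-1})$, respectively, and they are as follows.
\[
\begin{array}{c|c|cccccc}
k&\lambda_kM_k&P_i&Q_2&Q_3&Q_4&Q_5&Q_6\\ \hline
2&180&198&184&&&&\\
3&72&72&72&72&&&\\
4&36&36&36&36&40&&\\
5&18&18&18&22.5&28&33.75&\\
6&7.2&10.8&14.4&19.8&25.6&31.5&37.44
\end{array}
\]
In every row, all these values are at least $\lambda_kM_k$.
\end{proof}

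We can now bound the deficit.

\begin{theorem}
\label{thm:search}
If the quotas are attainable, then the output $\A$ of \qs\ satisfies
\[
D(\A)\leq\Big(\frac16+\eps\Big)\sum_{\tau\in\T}q_\tau+10\Lambda|\T|.
\]
\end{theorem}
\begin{proof}
Let $m=|\OO|=\sum_\tau q_\tau$. Take the numbers of Lemma
\ref{lem:prices}, and let $\Psi=\sum_{e\in U}\psi(a_e,d_e)$. By (i),
only elements covered by $\A$ contribute to $\Psi$. By (ii), all
elements of a set $A\in\A$ have the same value $d_e$, and by
(\ref{eq:close}), Lemma \ref{lem:upper} applies to them with $w=w(A)$.
Therefore
\[
\Psi\leq\sum_\tau z_\tau\,(36+\lambda_{k_\tau}w^+_\tau).
\]
By (iii), (\ref{eq:close}) and Lemma \ref{lem:lower}, the elements of a
set $O\in\OO$ of type $\tau$ contribute at least
$\lambda_{k_\tau}(w^-_\tau-\eta_O)\geq
\lambda_{k_\tau}w^+_\tau-72(\frac1T+\eta_O)$. Therefore
\[
\Psi\geq\sum_\tau q_\tau\lambda_{k_\tau}w^+_\tau-\frac{72\cdot61}{T}\,m.
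\]
We combine the two bounds, add $36m$ to both sides, and divide by
$216$. This gives
\[
\sum_\tau(q_\tau-z_\tau)\,\frac{36+\lambda_{k_\tau}w^+_\tau}{216}
\leq\Big(\frac16+\frac{61}{3T}\Big)m\leq\Big(\frac16+\eps\Big)m.
\]
All terms on the left are non-negative. If
$q_\tau-z_\tau\geq10\Lambda$, then $w^+_\tau=M_{k_\tau}$, and by
(\ref{eq:constants}) the term of $\tau$ is exactly its contribution to
$D(\A)$. Every other type contributes less than $10\Lambda$ to $D(\A)$.
\end{proof}

The constant $\frac16$ is tight for \qs, even for a single type whose
sets are the feasible triples of an input of \vbp. Take a cubic graph
of girth larger than $p$ \cite{ES}, with vertices $1,2,\ldots$ and $m$
edges. By taking disjoint copies, $m$ can be made even and arbitrarily
large. At every vertex $v$, give the three incident edges $e$ the
numbers $x_{v,e}=c\cdot10^{-v-1}$, one for each $c\in\{1,2,-3\}$. For
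every edge $e=uv$, let $y_e=-x_{u,e}-x_{v,e}$. Each of these $3m$
numbers defines an item, as in the first example of Section
\ref{sec:prelim}.

A sum of three of the numbers has the form $\sum_vc_v10^{-v-1}$ with
integers $|c_v|\leq9$, so it is zero only if every $c_v$ is zero. A
feasible triple cannot contain two or three $y$-items, as their edges
form a forest with at least two leaves, and each leaf requires its own
$x$-item. It follows that the feasible triples are the $m$ {\it edge
triples} $\{x_{u,e},x_{v,e},y_e\}$, and the $\frac{2m}3$ {\it vertex
triples}, each consisting of the three $x$-items of a vertex. Thus
$\opt=m$, and the quota $m$ is attainable. The algorithm may insert the
vertex triples one after another. It then stops, since any
$1\leq j\leq p$ edge triples intersect at least $j+1$ vertex triples.
The deficit is $\frac m6$, and the best completion of this selection
has $\frac{2m}3+\frac m2=\frac76\opt$ bins. Without quotas, exchanges of
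unbounded size are known to improve on the bound of \cite{HS}; see
\cite{Cyg,FY}. We do not know whether they help here.

\section{An asymptotic $(\frac76+\eps)$-approximation for \vbp}
\label{sec:main}
This section proves the main result. We start with an auxiliary
procedure that distributes items among identical windows. We then
outline the algorithm, and finally describe and analyze it in full.

\subsection{The filling of windows}
In \cite{EL12}, the items assigned to a kind of window are distributed
by round-robin, and excess items are removed from every bin. That
method uses the fact that the second resource is cardinality. For two
arbitrary resources we use the following standard vertex argument
instead.

\begin{lemma}
\label{lem:fill}
Let $W\in[0,1]^2$, let $X\geq1$ be an integer, and let $J$ be a set of
items with $s(J)\leq X\cdot W$. In time polynomial in $X$ and the input
length, $J$ can be partitioned into $X$ sets of size at most $W$ each,
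and at most $2X$ additional items.
\end{lemma}
\begin{proof}
We use induction on $X$. For $X=1$ we take $J$ itself. For $X>1$, the
polytope
\[
\Big\{u\in[0,1]^J:\ \sum_{i\in J}u_is_i=\frac{s(J)}X\Big\}
\]
contains the point with all coordinates equal to $\frac1X$. By Lemma
\ref{lem:vertex} we can find a vertex $u$, and it has at most two
fractional coordinates. The items with $u_i=1$ form the first set,
whose size is at most $W$. The fractional items become additional
items. The items with $u_i=0$ have a total size of at most
$(1-\frac1X)s(J)\leq(X-1)W$, and we apply the induction hypothesis to
them.
\end{proof}

\subsection{The sketch of the algorithm}
An item is large if one of its coordinates exceeds $\eps$. We partition
the large items into a constant number of cells. Every cell has two
rounded sizes. Each of them is obtained by linear grouping in one
dimension and by rounding up to a fine grid in the other. A
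configuration uses the same kind of rounded size for all its items, and
the space that it leaves is its window.

Every bin that has a free space of $\eps$ in some dimension is
described by a configuration. After removing a small volume of small
items from an optimal solution, all its other bins consist of large
items only. If such a bin has $k\geq2$ items, then each of its $k$
subsets of $k-1$ items is described by a configuration, so a linear
program can cover the bin at a cost of $\frac k{k-1}$.

The type of a set of large items records the number of its items in
every cell. For each type with at most six items, we guess the number
of these remaining bins that have this type, and we run \qs\ with the
guessed numbers as quotas. Every selected set becomes a bin. The selected
items may come from arbitrary bins of the optimal solution. This does
no harm, because the linear program sees only the number of remaining
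items in each cell. Finally, we solve the linear program for the
remaining items and round its solution. This yields the following
theorem.

\begin{theorem}
\label{thm:main}
For every fixed $\eps>0$ there is a deterministic polynomial time
algorithm for \vbp\ that uses at most $(\frac76+\eps)\opt+O_\eps(1)$
bins.
\end{theorem}

\subsection{A detailed description and analysis of the algorithm}
We prove the bound with $10\eps$ in place of $\eps$, which is
sufficient. An item $i$ is {\it large} if $\max\{s^1_i,s^2_i\}>\eps$,
and {\it small} otherwise. Let $L$ and $S$ be the sets of large and
small items. A feasible set has at most $\frac2\eps$ large items, so
$|L|\leq\frac2\eps\opt$.

\medskip\noindent{\bf Linear grouping.}
The rounding follows \cite{FL,BEK}. Let $\delta=\eps^2/2$, and note
that $\frac1\delta$ is an integer. Two large items are in the same
{\it class} if they have the same pair
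$(\lceil s^1_i/\delta\rceil,\lceil s^2_i/\delta\rceil)$. For every class
$K$ and every dimension $h\in\{1,2\}$, sort $K$ by non-increasing
$s^h_i$, breaking ties by index. We call this the {\it $h$-order} of
$K$. Cut it into consecutive {\it $h$-groups} of
$\gamma_K=\lceil\eps^2|K|\rceil$ items, where the last group may be
smaller. A {\it cell} is a non-empty intersection of a $1$-group and a
$2$-group. The set $H$ of cells is a partition of $L$, and
$|H|\leq(\frac1\delta+1)^2/\eps^4$.

The {\it $h$-rounded size} of a large item is the following vector. Its
coordinate $h$ is the {\it smallest} value of $s^h$ in the $h$-group of
the item. Its other coordinate is the corresponding coordinate of the
item, rounded {\it up} to a multiple of $\delta$. Both rounded sizes of
an item are at most $(1,1)$, and they depend only on its cell.

\medskip\noindent{\bf Constructing the linear program.}
The {\it type} of a set $B\subseteq L$ is the vector
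$(|B\cap c|)_{c\in H}$. A {\it configuration} $C$ consists of a
{\it mode} $h\in\{1,2\}$ and a non-negative integer $n(c,C)$ for every
cell $c$. We say that $C$ has $n(c,C)$ {\it slots} for $c$, where the
size of each of them is the $h$-rounded size of the items of $c$. We
require that there are at most $\frac2\eps$ slots, and that their total
size is at most $(1,1)$. The {\it window} $W_C$ is $(1,1)$ minus the
total size of the slots. The set $\C$ of configurations has $O_\eps(1)$
members.

A feasible set is called {\it loose} if its size is at most $1-\eps$ in
at least one dimension.

\begin{lemma}
\label{lem:loose}
Suppose that $B$ is loose, or consists of a single large item. Then
there is a configuration $C(B)$ such that $n(c,C(B))=|B\cap c|$ for all
$c\in H$, and $s(B\cap S)\leq W_{C(B)}$.
\end{lemma}
\begin{proof}
For a single large item either mode can be used. If $B$ is loose,
choose $h$ so that the size of $B$ in dimension $3-h$ is at most
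$1-\eps$. Replace the sizes of its large items by their $h$-rounded
sizes. The total size does not increase in dimension $h$, and it
increases by at most $\frac2\eps\cdot\delta=\eps$ in the other
dimension. Hence the total size, including the small items, is still at
most $(1,1)$.
\end{proof}

For a set $R\subseteq L$ we define the following linear program, which
is modeled on the one in \cite{EL12}. The variable $x_C$ is the number
of bins with configuration $C$, and $Y_{i,C}$ is the fraction of the
small item $i$ that is assigned to the windows of these bins.
\begin{align}
\min\quad&\sum_{C\in\C}x_C\nonumber\\
\mbox{s.t.}\quad&\sum_{C\in\C}n(c,C)\,x_C\geq|R\cap c|
&&\forall c\in H\label{lp:large}\\
&\sum_{C\in\C}Y_{i,C}=1&&\forall i\in S\label{lp:small}\\
&\sum_{i\in S}s^h_i\,Y_{i,C}\leq W^h_C\,x_C
&&\forall C\in\C,\ h\in\{1,2\}\label{lp:window}\\
&x_C\geq0,\quad Y_{i,C}\geq0&&\forall C\in\C,\ i\in S.\nonumber
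\end{align}
The program has polynomial size. It is feasible, by Lemma
\ref{lem:loose} applied to single items. We denote its optimal value by
$\lp(R)$.

\medskip\noindent{\bf Rounding the solution.}
Since one coordinate of every large item was rounded down, an item need
not fit into a slot of its own cell. We correct this by a shift.

\begin{lemma}
\label{lem:round}
For every $R\subseteq L$, the items of $R\cup S$ can be packed in
polynomial time into at most $(1+2\eps)\lp(R)+4\eps\,\opt+O_\eps(1)$
bins.
\end{lemma}
\begin{proof}
Let $(x,Y)$ be an optimal vertex. For every $C\in\C$, open
$X_C=\lfloor x_C\rfloor+1$ bins with configuration $C$. These are at
most $\lp(R)+|\C|$ bins.

We first pack the large items. By (\ref{lp:large}), every item of $R$
can be assigned tentatively to a separate slot for its cell. Fix a
class $K$ and a mode $h$. Let $i_1,i_2,\ldots$ be the items of $K$ that
are assigned to bins of mode $h$, listed in the $h$-order. Pack the
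first $\gamma_K$ of them (or all of them, if there are fewer) into
dedicated bins, and move every other item $i_{j+\gamma_K}$ to the slot
of $i_j$. The item $i_{j+\gamma_K}$ comes at least $\gamma_K$ positions
after $i_j$ in the $h$-order of $K$, so it belongs to a later
$h$-group. Hence it fits into this slot in dimension $h$. It also fits
in the other dimension, since the two items are in the same class. Over
all classes and both modes, the number of dedicated bins is at most
\[
2\sum_K\gamma_K\leq2\eps^2|L|+O_\eps(1)\leq4\eps\,\opt+O_\eps(1).
\]

We next pack the small items. By Lemma \ref{lem:vertex}, at most
$|H|+|S|+2|\C|$ variables are positive. By (\ref{lp:small}), every
small item has a positive variable, so at most $|H|+2|\C|=O_\eps(1)$
small items have more than one. These items get dedicated bins. Every
other small item belongs to exactly one of the sets
$S_C=\{i\in S:Y_{i,C}=1\}$, and (\ref{lp:window}) gives
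$s(S_C)\leq X_CW_C$. We apply Lemma \ref{lem:fill} to $S_C$, and place
the resulting $X_C$ sets in the windows of the bins with configuration
$C$. All these bins are feasible. There remain at most $2\sum_CX_C$
small items. Any $\frac1\eps$ small items fit into one bin, so they
require at most $2\eps\sum_CX_C+1$ further bins. Adding up gives the
claim.
\end{proof}

\medskip\noindent{\bf Choosing the quotas.}
Let $U=L$, and let $\F$ be the family of all feasible sets that consist
of at least two and at most six large items. Feasibility refers here to
the original sizes. The sets of $\F$ are partitioned according to their
types, as defined above. We have $|\F|\leq n^6$ and
$|\T|\leq(|H|+1)^6=O_\eps(1)$.

\begin{lemma}
\label{lem:quotas}
There are attainable quotas $(q_\tau)_{\tau\in\T}$, with
$m=\sum_\tau q_\tau\leq\opt$, that have the following property. If $\A$
is any selection that respects them, and $R$ is the set of large items
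not covered by $\A$, then
\[
|\A|+\lp(R)\leq m+D(\A)+\frac76(\opt-m)+2\eps\,\opt.
\]
\end{lemma}
\begin{proof}
Consider an optimal solution. From each of its bins, remove small items
one at a time, until the removed items have a total size of at least
$\eps$ in some dimension, or no small item is left. The total size
removed from a bin is at most $(2\eps,2\eps)$. Every resulting bin is
loose or contains only large items. We call a resulting bin
{\it tight} if it is not loose and has at least two items. Thus a tight
bin consists of large items, and Lemma \ref{lem:loose} applies to every
bin that is not tight.

Let $\OO$ be the family of tight bins with at most six items, and let
$q_\tau=z_\tau(\OO)$. These quotas are attainable, and
$m=|\OO|\leq\opt$.

Let $\A$ respect the quotas. For every $\tau$, {\it mark} $z_\tau(\A)$
arbitrary bins of type $\tau$ in $\OO$. In every cell, the marked bins
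contain exactly as many items as the sets of $\A$. Therefore the
unmarked bins, including those outside $\OO$, contain exactly
$|R\cap c|$ items of every cell $c$. Starting from zero, we build a
solution of the linear program as follows.
\begin{enumerate}
\item Add $2\eps\,\opt$ to the variable of a configuration with no
slots, and assign all removed small items to this configuration. Its
window is $(1,1)$.
\item For every bin $B$ that is not tight, add $1$ to $x_{C(B)}$, and
assign the small items of $B$ to $C(B)$.
\item Let $B$ be an unmarked tight bin with $k$ items. For every
$i\in B$ the set $B\setminus\{i\}$ is loose, since $i$ is large. Add
$\frac1{k-1}$ to $x_{C(B\setminus\{i\})}$ for every $i\in B$.
\end{enumerate}
Every small item is assigned exactly once, and each step adds at least
as much window space as it uses, so (\ref{lp:small}) and
(\ref{lp:window}) hold. In the third step, every item of $B$ belongs to
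$k-1$ of the $k$ subsets. Hence every unmarked bin $B$ contributes
exactly $|B\cap c|$ to the left hand side of (\ref{lp:large}), and these
constraints hold as well.

The first step costs $2\eps\,\opt$. Each of the $\opt-m$ bins outside
$\OO$ costs either $1$, or $\frac k{k-1}$ for some $k\geq7$, and thus
at most $\frac76$. The unmarked bins of $\OO$ cost
\[
\sum_\tau(q_\tau-z_\tau(\A))\Big(1+\frac1{k_\tau-1}\Big)=m-|\A|+D(\A).
\]
The claim follows by summing these costs.
\end{proof}

\medskip\noindent{\bf The complete algorithm.}
We compute the cells, the configurations and the family $\F$. For every
vector of quotas in $\{0,1,\ldots,n\}^{\T}$ we run \qs, pack every set of
its output $\A$ into a separate bin, and pack all other items using
Lemma \ref{lem:round}. Every vector yields a feasible solution, and we
return the best one. There are $(n+1)^{|\T|}$ vectors, so the running
time is polynomial for fixed $\eps$.

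Consider the iteration that uses the quotas of Lemma \ref{lem:quotas}.
By Theorem \ref{thm:search} we have
$D(\A)\leq(\frac16+\eps)m+O_\eps(1)$. Since $m\leq\opt$,
\[
|\A|+\lp(R)\leq\Big(\frac76+\eps\Big)m+\frac76(\opt-m)+2\eps\,\opt+O_\eps(1)
\leq\Big(\frac76+3\eps\Big)\opt+O_\eps(1).
\]
By Lemma \ref{lem:round}, and since $\eps\leq\frac1{10}$, the number of
bins in this iteration is at most
\[
(1+2\eps)\Big(\frac76+3\eps\Big)\opt+4\eps\,\opt+O_\eps(1)
\leq\Big(\frac76+10\eps\Big)\opt+O_\eps(1).
\]
This completes the proof of Theorem \ref{thm:main}.

\end{document}
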